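\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{booktabs,array,tabularx,float,microtype}
\usepackage[hidelinks]{hyperref}
\newcolumntype{Y}{>{\raggedright\arraybackslash}X}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Oh}{\widehat O}

\title{Subcubic algorithms for largest convex subsets and related problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We find a largest subset in convex position among $n$ planar points in truly subcubic time, improving the $O(n^3)$ bound of Chv\'atal and Klincsek from 1980. Let $\omega$ be the matrix multiplication exponent. Our algorithm is deterministic and takes $O(n^{\omega+1/3+\varepsilon})$ time for every fixed $\varepsilon>0$, which is $O(n^{2.584})$ with $\omega\le9/4$. It cuts long convex chains at pivots and rejoins the pieces by max-plus products of small range. A pivot is a point with a tangent direction, and a crossing argument shows that $\Ot((n/u)^{3/2})$ pivots meet any polynomial-size family of chains with $u\ge n^{1/3}$ edges. The same decomposition counts convex polygons of any fixed size in $O(n^{\omega+\varepsilon})$ time. It also reduces largest empty convex polygon and maximum-weight convex polygon to max-plus multiplication, making both truly subcubic.
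\end{abstract}

\section{Introduction}
A planar point set is in convex position if all its points are vertices of its convex hull. The largest convex subset problem, the algorithmic form of the Erd\H os--Szekeres problem, asks for such a subset of maximum cardinality among $n$ given points. Chv\'atal and Klincsek~\cite{ck} solve it in $O(n^3)$ time by dynamic programming. Edelsbrunner and Guibas~\cite{eg} obtain the same time in linear space by sweeping the dual arrangement; see~\cite{eppstein} for background. We know of no earlier bound $O(n^{3-\delta})$ with constant $\delta>0$. We lower the exponent to $\omega+1/3$.

Our algorithm resembles, and takes the idea of deterministically hitting compressed witnesses from, the pivot method of di Gravina and Di Gregorio~\cite[Section 4]{dd} for colored range longest increasing subsequence (LIS). At each scale $u$ of the optimum, they hit compressed witnesses with $\Ot(n/u)$ pivots and join the two sides of a pivot by a min-plus product of range $O(u)$. Zwick's bridging sets~\cite{zwick} are an earlier use of this tradeoff. Two increasing chains can always be joined at a common point, but two convex chains must also share a tangent there. There are thus $\Theta(n^2)$ candidate pivots, and incidence counting gives only $\Ot(n^2/u)$. We obtain $\Ot((n/u)^{3/2})$ by adapting Dey's crossing argument for $k$-sets~\cite{dey} to overlapping chains. Where~\cite{dd} composes frontiers across value blocks, we compose pivot graphs across the blocks of a nested dissection~\cite{lrt} of the dual arrangement.

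\paragraph{Notation.} The input is a set $S$ of $n\ge3$ points $p=(x_p,y_p)$, and $k$ is the optimum cardinality. We hide powers of $\log n$ in $\Ot$, and a factor $n^\varepsilon$, for arbitrarily small fixed $\varepsilon>0$, in $\Oh$. The exponent $\omega$ is taken in characteristic zero.

\paragraph{Model.} Algorithms run on a word RAM with constant-time coordinate comparisons and orientation tests. Real weights occur only in Section~\ref{sec:weighted}, where we use a real RAM. A symbolic shear makes the first coordinates distinct. We assume that no three points are collinear; the end of Section~\ref{sec:main} removes this assumption from the main theorem.

Table~\ref{tab:results} lists the bounds. Its numerical values use the recent bound $\omega\le9/4$~\cite{openai}. The main result is subcubic without it: $\omega<2.371339$~\cite{advxxz} gives $O(n^{2.705})$. Only the last two rows depend on the subcubic APSP algorithms of~\cite{av,cimy}.
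\begin{table}[H]
\centering\small\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\linewidth}{@{}>{\raggedright\arraybackslash}p{.40\linewidth}>{\raggedright\arraybackslash}p{.20\linewidth}Y@{}}
\toprule
Problem & Previous bound & This work\\
\midrule
Largest convex subset & $O(n^3)$~\cite{ck,eg} & $\Oh(n^{\omega+1/3})$, so $O(n^{2.584})$\\
Counting convex $K$-gons, fixed $K\ge5$ & $O(n^3)$~\cite{mrsw} & $\Oh(n^{\omega})$, so $O(n^{2.251})$\\
Largest empty convex polygon & $O(n^3)$~\cite{ar,deo} & $\Ot(n^\tau)$\\
Maximum-weight convex polygon & $O(n^3)$~\cite{islands} & $\Ot(n^\tau)$\\
\bottomrule
\end{tabularx}
\caption{Worst-case deterministic times. Here $\tau<3$ is an exponent for max-plus multiplication.}
\label{tab:results}
\end{table}

\section{Largest convex subset by pivot contraction}\label{sec:main}
\begin{theorem}\label{thm:main}
A largest subset in convex position among $n$ planar points can be found deterministically in $\Oh(n^{\omega+1/3})$ time.
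\end{theorem}

\subsection{Tours and blocks}
\paragraph{State graph.} We use the dual arrangement of~\cite{eg}, described by a rotating tangent. Measure directions counterclockwise from the downward vertical, so that angles in $(0,\pi)$ point rightwards in order of increasing slope. An \emph{event} is an ordered pair $(p,q)$ of distinct points, and its angle is the direction of $q-p$. A point $p$ takes part in the $2n-2$ events $(p,q)$ and $(q,p)$. Their angles are distinct and cut $[0,2\pi]$ into $2n-1$ intervals. These intervals, labeled by $p$, are the \emph{states} of $p$.

The directed graph $G$ has the states as vertices. For an event $(p,q)$, let $p^-,q^-$ be the states of $p,q$ that end at it and $p^+,q^+$ those that start at it. The event has three \emph{transitions}: the edges $p^-\to p^+$ and $q^-\to q^+$, and the \emph{jump} $p^-\to q^+$. A walk \emph{passes} an event if it uses one of these transitions. Each point also has a \emph{seam edge} from its last state to its first state. Sorting around every point constructs $G$ in $O(n^2\log n)$ time.

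The \emph{weight} of a walk is its number of jumps, and its \emph{winding} is its number of seam edges. A \emph{tour} is a closed walk of winding one, up to the choice of starting vertex. Every transition increases the left endpoint of the current interval, so $G$ is acyclic without its seam edges.

\begin{lemma}[Tours]\label{lem:tour}
For $j\ge3$, tours of weight $j$ correspond bijectively to $j$-point subsets in convex position. The jumps are the counterclockwise hull edges, and the seam edge belongs to the leftmost vertex.
\end{lemma}
\begin{proof}
Read a tour from its seam edge. Its jumps $(p_1,p_2),\ldots,(p_j,p_1)$ have strictly increasing angles in $(0,2\pi)$. Fix one jump and follow the signed distance to the left of its line along the other $j-1\ge2$ jumps, in cyclic order. The increments are first positive, then zero at most once, then negative, and they sum to zero. Every nonempty proper prefix sum is therefore positive. Thus all other vertices lie strictly to the left of each jump, and the polygon is strictly convex. Conversely, the counterclockwise edges of a convex polygon, read from its leftmost vertex, have strictly increasing angles. They determine a unique tour.
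\end{proof}

\paragraph{Block decomposition.} For a set $U$ of events, let $G[U]$ consist of their transitions. Its \emph{boundary} $\partial U$ is the set of states with exactly one end at an event of $U$; the other end is at an event outside $U$ or at angle $0$ or $2\pi$.

\begin{lemma}[Small boundaries]\label{lem:blocks}
In $\Ot(n^2)$ time the set of events can be recursively bipartitioned into blocks, down to singletons, so that for every constant $\gamma\ge2$,
\begin{equation}\label{eq:sum}
 \sum_{\text{blocks }U}|\partial U|^\gamma=\Ot(n^\gamma).
\end{equation}
\end{lemma}
\begin{proof}
Draw the curve $\theta\mapsto x_p\cos\theta+y_p\sin\theta$ over $[0,2\pi]$ for each $p$. Two curves meet exactly at their two events, no three curves are concurrent, and the arcs are the states. Hence the events, joined by the states between them, form a planar graph of maximum degree four.

The planar separator theorem~\cite{lt} splits an $N$-vertex planar graph, in linear time, into two nonadjacent parts of size at most $2N/3$ and a separator of size $O(\sqrt N)$. Add the separator to the smaller part, and split constant-size blocks evenly. A block $A$ then has children of size at most $3|A|/4$, joined by a set $C_A$ of $O(\sqrt{|A|})$ states. The depth is $h=O(\log n)$.

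Let $Z$ be the $2n$ first and last states. Each state of $\partial U$ lies in $Z$ or in $C_A$ for a proper ancestor $A$ of $U$. By convexity,
\[
 |\partial U|^\gamma\le(h+1)^{\gamma-1}\Bigl(|\partial U\cap Z|^\gamma+\sum_A|\partial U\cap C_A|^\gamma\Bigr).
\]
A state lies in at most two boundaries per depth. Thus $\sum_U|\partial U\cap C|^\gamma\le2(h+1)|C|^\gamma$ for any set $C$ of states. The blocks at one depth are disjoint and $\gamma/2\ge1$, so $\sum_A|C_A|^\gamma=O(hn^\gamma)$. These estimates give~\eqref{eq:sum}.
\end{proof}

\begin{lemma}[Block composition]\label{lem:compose}
Let $U$ have children $U_1,U_2$. Then $\partial U\subseteq\partial U_1\cup\partial U_2$. Every nonempty path of $G[U]$ between states of $\partial U$ is, in a unique way, a concatenation of nonempty paths, each in some $G[U_i]$ with both ends in $\partial U_i$.
\end{lemma}
\begin{proof}
The inclusion follows from the definition. Split the path into maximal stretches whose transitions belong to one child. The ends of each stretch lie on the boundary of that child. An interior state of a stretch has both its events in that child, so no further cut is possible.
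\end{proof}

\subsection{Pivots for long convex walks}
A walk is \emph{on} a point set $X$ if it uses only states of points in $X$. We use Sz\'ekely's multigraph crossing lemma~\cite{szekely}: if a multigraph has $m$ vertices, $e$ edges and edge multiplicity at most $c$, then either $e=O(mc)$ or every plane drawing has $\Omega(e^3/(cm^2))$ crossings. The charging of crossings to common tangents below is due to Dey~\cite{dey}.

\begin{lemma}[A popular state]\label{lem:popular}
Let $X\subseteq S$ have $m$ points and let $u\ge m^{1/3}$. Given $z\ge1$ walks on $X$, each of weight $u$ and winding at most one, some state lies on $\Omega(z(u/m)^{3/2})$ of them. Moreover, $u\le4m$.
\end{lemma}
\begin{proof}
Let $c$ be the largest number of the walks containing one state. Split the jumps of each walk at its seam edge and wherever the angle passes $\pi$. This gives at most four groups. Keep the subwalk from the first to the last jump of a largest group. It traces an $x$-monotone chain with at least $u/4$ edges, so $u\le4m$. At least half of the chains run in the same horizontal direction; discard the others. After rotating the plane by $\pi$ if necessary, the remaining chains run rightwards and are graphs of convex piecewise linear functions. At each noncritical slope between those of its first and last edges, a subwalk is at the vertex touched by the supporting line of that slope.

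\emph{Events on one chain.} Each subwalk passes at most $2m$ events with both points in $X$. To see this, fix $q\in X$ and put
\[
 \psi_q(a)=\min_p\{y_p+a(x_q-x_p)\}-y_q,
\]
where $p$ ranges over the vertices of the chain. This concave function is the height above $q$ of the supporting line of slope $a$. Suppose that the subwalk is at $p\ne q$ just before it passes an event involving $p$ and $q$. At the slope of that event, $\psi_q$ vanishes and has left derivative $x_q-x_p\ne0$. A concave function has at most two zeros with nonzero left derivative, which proves the bound. Also, an event has two incoming states, so at most $2c$ subwalks pass it.

\emph{Crossings of two chains.} Suppose that the edges of chains $f$ and $g$ have $t\ge3$ proper crossings. We show that the two subwalks pass at least $t-2$ common events with both points in $X$. On the common domain, $f-g$ changes sign at each proper crossing. Hence $\{f\ne g\}$ has components $I_0<\cdots<I_t$ of alternating signs. For $1\le i\le t-1$, the difference vanishes at both ends of $I_i$. Choose $\xi_i\in I_i$ maximizing $|f-g|$. If $f>g$ there, the one-sided derivatives satisfy
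\[
 g'_-(\xi_i)\le f'_-(\xi_i)\le f'_+(\xi_i)\le g'_+(\xi_i),
\]
and the other case is symmetric. So $f$ and $g$ have distinct supporting lines at $\xi_i$ with a common slope $a_i$. Convexity makes the $a_i$ nondecreasing. The vertical order of the two lines alternates with $i$, so $a_1<\cdots<a_{t-1}$.

By continuity, each interval $(a_i,a_{i+1})$ contains a first slope at which the supporting lines coincide. Just before it the lines are distinct, so they touch distinct vertices $p$ of $f$ and $q$ of $g$. At that slope the common line contains $p$ and $q$. The slope lies strictly between the first and last edge slopes of both chains, so both subwalks pass the rightward event involving $p$ and $q$. The $t-2$ intervals give distinct events.

\emph{Summation.} A pair of chains thus has at most two more proper crossings than common events within $X$. Summing over pairs gives at most $z^2+2zmc$ proper crossings. The chains form a multigraph on $X$ with at least $zu/8$ edges. Its multiplicity is at most $c$, because equal jumps share a state. Drawing parallel edges slightly apart creates no further crossings. The crossing lemma gives
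\[
 zu=O(mc)\qquad\text{or}\qquad \frac{z^3u^3}{cm^2}=O(z^2+zmc).
\]
Therefore $c=\Omega(z\min\{u/m,\ u^3/m^2,\ (u/m)^{3/2}\})$. For $m^{1/3}\le u\le4m$, this minimum is at least $(u/m)^{3/2}/2$.
\end{proof}

\paragraph{Compressed witnesses.} Number the states so that those of each point are consecutive in angular order. A walk of weight $j$ and winding at most one consists of at most $j+2$ runs of consecutive states. We store only the ends of these runs. Copying, splitting and concatenation then take time proportional to one plus the weight, however many states are visited.

\begin{lemma}[Deterministic pivots]\label{lem:pivots}
For walks as in Lemma~\ref{lem:popular}, a set of $O((m/u)^{3/2}\log(2+z))$ states meeting every walk can be computed in $\Ot(zu)$ time, provided $z=n^{O(1)}$.
\end{lemma}
\begin{proof}
Repeatedly choose a state on the largest number of surviving walks and delete those walks. Lemma~\ref{lem:popular} applies to each surviving family, so every choice deletes an $\Omega((u/m)^{3/2})$ fraction. This proves the size bound.

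Merge overlapping runs within each walk, leaving $O(zu)$ integer intervals in total. The maximum coverage is attained at an interval endpoint. Maintain it in a segment tree on the sorted endpoints, with range addition and a global maximum. Also list each interval at its canonical nodes. When a state is chosen, scan and empty the lists on its root-to-leaf path, and subtract all intervals of each surviving walk found. Each list entry is scanned at most once and each interval is subtracted once.
\end{proof}

\subsection{Contraction algorithm}
\paragraph{Algebraic primitive.} Let $s$ and $R\ge1$ be polynomially bounded. The max-plus product of two $s\times s$ matrices with entries in $\{-\infty,0,\ldots,R\}$, with a maximizing inner index for every finite entry, takes deterministic $\Oh(Rs^\omega)$ time~\cite{agm,an}; see also~\cite{zwick}.

\paragraph{Sketches.} A \emph{sketch} on $X$ is a directed multigraph whose vertices are states of points in $X$. Each edge $x\to y$ stores a \emph{witness}: a walk of $G$ on $X$ from $x$ to $y$, of winding at most one. The edge inherits the weight and winding of its witness. We drop edges with empty witnesses and keep one heaviest edge for each ordered pair and winding. Every walk of a sketch expands to a walk of $G$ with the same ends, weight and winding. In particular, the edges of winding zero form an acyclic graph, and no tour of a sketch has weight above $k$.

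\begin{lemma}[Pivot contraction]\label{lem:contract}
Let $H$ be an $s$-vertex sketch on a set of $m$ points. Suppose its edge weights are at most $3u$ for an integer $u$ with $m^{1/3}\le u\le2n$. Let $T$ be a set of its vertices and put $\rho=(m/u)^{3/2}$. In $\Oh(u(s+\rho)^\omega)$ time one can construct a sketch $H'$ on the same points, with edge weights at most $3u$ and vertex set $T\cup P$, where $|P|=O(\rho\log n)$, such that:
\begin{enumerate}
\item For every winding-zero walk of $H$ between vertices of $T$, there is a winding-zero walk of $H'$ with the same ends and at least the same weight.
\item If $H$ has a tour of weight at least $u$, then $H'$ has a tour of at least that weight.
\end{enumerate}
If $H$ has tours but all have weight below $u$, the algorithm detects this and returns a heaviest one.
\end{lemma}
\begin{proof}
\emph{Capped distances.} For $c\in\{0,1\}$, let $D_c(x,y)$ be the maximum weight of a walk from $x$ to $y$ in $H$ with winding $c$. These are longest-path values in an acyclic graph on two copies of the vertices: winding-zero edges appear within each copy, and winding-one edges go from the first copy to the second. Take its weight matrix with zero diagonal and square it $\lceil\log_2(2s)\rceil$ times, lowering entries above $5u$ to $5u$ each time. Since weights are nonnegative, this computes every $\min\{D_c(x,y),5u\}$.

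A finite product entry below $5u$ is the sum of two entries below $5u$. Using the maximizing indices, we can thus maintain its expansion in $G$ at cost $O(u)$ per entry and squaring. We obtain a walk $W_c(x,y)$ of weight $D_c(x,y)$ whenever $0\le D_c(x,y)<5u$. The maximum tour weight of $H$ is $\max_xD_1(x,x)$, which proves the last assertion.

\emph{Pivots.} Call $W_c(x,y)$ \emph{long} if its weight is at least $u$, and \emph{short} otherwise. Cut each long walk into between one and four consecutive chunks of weight exactly $u$, followed by a remainder of weight below $u$. Apply Lemma~\ref{lem:pivots} to the at most $8s^2$ chunks to obtain $P$. Mark one occurrence of a pivot in every chunk. The marks split each long walk into a \emph{head} up to the first mark, \emph{links} between consecutive marks, and a \emph{tail} from the last mark. Heads have weight at most $u$; links and tails have weight at most $2u$.

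\emph{New edges.} Insert into $H'$ all links, all heads starting in $T$, all tails ending in $T$, and all short walks with both ends in $T$. For each $a,b\in P$ and $c\in\{0,1\}$, also insert a heaviest \emph{join} of winding $c$, if one exists. A join is a tail from $a$ to some vertex $x$ of $H$, followed by a head from $x$ to $b$. Tabulate the heaviest head and tail for each pair of ends and each winding. Three max-plus products, for the winding pairs $(0,0)$, $(0,1)$ and $(1,0)$, then give the required joins. Their dimensions are at most $s+|P|$ and their range is $O(u)$. All new edges have weight at most $3u$, and writing their witnesses costs $O(u(s+|P|)^2)$. The time bound follows.

\emph{Correctness.} Consider a heaviest winding-zero walk between two given vertices of $T$, or a heaviest tour of weight at least $u$. In the first case, if the weight is below $u$, the corresponding short walk suffices. Otherwise, scan the edges in $H$ and close a segment as soon as its weight reaches $u$. Each closed segment has weight below $4u$. Append the leftover edges to the last segment. All segments now have weight in $[u,5u)$.

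Each segment is heaviest for its ends and winding, since replacing it would otherwise improve the whole walk. Replace it by the corresponding long walk $W_c(x,y)$; the total weight and winding do not change. Cut the result at its marks. A piece within one long walk is a link. A piece across two consecutive long walks is a join of winding at most one, so $H'$ has a walk with the same ends and winding and at least the same weight. For a walk between vertices of $T$, the first head and last tail were inserted directly. For a tour, the last tail and first head form one more join, also when there is only one segment. This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Contracting the blocks.} For a block $U$, let $X_U$ be the points taking part in its events, and put $m_U=|X_U|$ and $u_U=\lceil m_U^{1/3}\rceil$. For each $p\in X_U$, the state preceding its first event in $U$ lies in $\partial U$. Hence $m_U\le|\partial U|$. We construct bottom-up a sketch $H_U$ on $X_U$ with these properties:
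\begin{itemize}
\item It has $O(|\partial U|\log n)$ vertices, including $\partial U$.
\item Its edges have winding zero and weight at most $3u_U$.
\item For every path of $G[U]$ between boundary states, it has a walk with the same ends and at least the same weight.
\end{itemize}
For a single event, use its three transitions. For a block with children $U_1,U_2$, take the union of their sketches. It has the third property by Lemma~\ref{lem:compose}, and the second because $X_{U_i}\subseteq X_U$. Apply Lemma~\ref{lem:contract} with $T=\partial U$ and $u=u_U$. Here $\rho\le m_U\le|\partial U|$, so the output has all three properties. Its size bound does not depend on the children's sizes, so logarithmic factors do not accumulate. The step costs
\[
 \Oh\bigl((|\partial U_1|+|\partial U_2|)^{\omega+1/3}\bigr).
\]
By~\eqref{eq:sum}, the total is $\Oh(n^{\omega+1/3})$.

\emph{Closing the tour.} The boundary of the root block consists of all first and last states. Add the $n$ seam edges to its sketch to obtain $H^{(0)}$. A tour of $G$ is a path from the first to the last state of one point, followed by that point's seam edge. Thus $H^{(0)}$ has maximum tour weight $k$.

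For $j=0,1,\ldots$, apply Lemma~\ref{lem:contract} to $H^{(j)}$ with $m=n$, $T=\varnothing$ and $u_j=2^j\lceil n^{1/3}\rceil$. If $k<u_j$, it returns a heaviest tour, and Lemma~\ref{lem:tour} gives a largest convex subset. Otherwise its output $H^{(j+1)}$ still has maximum tour weight $k$, and its edge weights are at most $3u_{j+1}$. Since $k\le n$, there are $O(\log n)$ rounds, all with $u_j\le2n$. The sketch $H^{(j)}$ has $\Ot((n/u_j)^{3/2})$ vertices, so round $j$ costs
\[
 \Oh\bigl(u_j(n/u_j)^{3\omega/2}\bigr).
\]
This bound decreases with $j$ and is $\Oh(n^{\omega+1/3})$ at $j=0$.
\end{proof}

\paragraph{Collinear points.} If all points lie on a line, the answer is two. Otherwise build $G$ for a symbolic perturbation of $S$ in general position. Call a state \emph{flat} if its two events have equal angles before the perturbation. Give each flat state an additional \emph{blocked} copy. A jump into a flat state enters the blocked copy, and no jump leaves a blocked copy. Other transitions remain blocked until they reach a state that is not flat. This forbids exactly the walks with two consecutive jumps of equal unperturbed angle and no seam edge between them. The proof of Lemma~\ref{lem:tour} then applies to the original points. Boundaries at most double. For Lemma~\ref{lem:pivots}, project the walks to $G$ and take both copies of each pivot. The rest of the algorithm is unchanged.

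\section{Counting convex polygons}\label{sec:count}
\begin{theorem}\label{thm:count}
For $3\le K\le n$, the numbers of $j$-point subsets in convex position, for all $3\le j\le K$, can be computed deterministically in $\Oh(K^2n^\omega)$ time.
\end{theorem}
\begin{proof}
Work in $\mathbb Z[t]/(t^{K+1})$ and give a path with $j$ jumps the value $t^j$. For $x,y\in\partial U$, let $A_U(x,y)$ be the sum of the values of the nonempty paths from $x$ to $y$ in $G[U]$. Singleton blocks are immediate. For a block with children $U_1,U_2$, pad their matrices with zeros to the index set $\partial U_1\cup\partial U_2$, of size $b$, and let $B$ be their sum. Acyclicity gives $B^b=0$. By the uniqueness in Lemma~\ref{lem:compose}, $A_U$ is the restriction to $\partial U$ of
\[
 \sum_{i\ge1}B^i=\prod_{i=0}^{\lceil\log_2b\rceil}\bigl(I+B^{2^i}\bigr)-I.
\]
This takes $O(\log n)$ matrix products.

A path with given ends is determined by the sequence of points to which it jumps. Every coefficient of these powers and partial products is therefore at most $n^K$. Packing each polynomial into an integer of $O(K^2\log n)$ bits makes a product cost $\Oh(K^2b^\omega)$. Equation~\eqref{eq:sum} gives the total time. At the root, add the entries from the first to the last state of each point. By Lemma~\ref{lem:tour}, the coefficient of $t^j$ is the required count.
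\end{proof}

\paragraph{All sizes together.} Setting $t=1$ instead of truncating counts all tours with $\Oh(n^\omega)$ arithmetic operations. Subtract the $n$ tours without jumps and the $\binom n2$ tours with two jumps to obtain the number of convex polygons. The algorithm of~\cite{mrsw} uses $O(n^3)$ operations. In both cases the numbers may have $\Theta(n)$ bits.

\section{Weighted polygons and related problems}\label{sec:weighted}
Suppose each ordered pair has a real weight $w(p,q)$ and each point has a real weight $w_0(p)$. The \emph{score} of a convex polygon is the sum of $w$ over its counterclockwise edges, plus $w_0$ at its leftmost vertex.

\begin{theorem}\label{thm:weighted}
If the max-plus product of $s\times s$ matrices takes $O(s^\tau)$ time for a constant $\tau\ge2$, then a maximum-score convex polygon with vertices in $S$ can be found in $\Ot(n^\tau)$ time.
\end{theorem}
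\begin{proof}
Give the jump at $(p,q)$ score $w(p,q)$ and other transitions score zero. Replace each state by four copies recording the number of jumps so far, capped at three. For each block, compute the maximum path scores between copies of its boundary states. By Lemma~\ref{lem:compose}, these follow from the children's matrices by $O(\log n)$ max-plus squarings of dimension $b\le4(|\partial U_1|+|\partial U_2|)$. Equation~\eqref{eq:sum} bounds the total time. At the root, maximize over $p$ the sum of $w_0(p)$ and the entry from its first state with counter zero to its last state with counter three. Lemma~\ref{lem:tour} shows that this is the optimum.

For traceback, retain all intermediate matrices. The optimal path visits each state at most once. Hence each squaring has at most $b$ entries representing nonempty subpaths to expand, and a scan finds each inner index in $O(b)$ time. Traceback costs $\Ot(n^2)$ by~\eqref{eq:sum}.
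\end{proof}

Max-plus multiplication reduces to APSP on a three-layer graph. Alman and Vassilevska Williams~\cite{av} report a truly subcubic APSP algorithm, and Chan, Itakura, Ma and Yu~\cite{cimy} give a deterministic one for real weights. We may therefore take $\tau<3$.

\paragraph{Enclosed weight.} Given point weights $c$, the maximum-weight convex polygon maximizes the total weight of the input points in the closed polygon. As in~\cite{eorw}, let $\beta(p,q)$ be the weight of the points below segment $pq$ whose first coordinates lie strictly between $x_p$ and $x_q$. Sweeping rightwards from each point, with partial sums ordered by slope, computes all these values in $O(n^2\log n)$ time. Set
\[
 w_0(p)=c(p),\qquad
 w(p,q)=\begin{cases}-\beta(p,q)&x_p<x_q,\\ \beta(p,q)+c(p)&x_p>x_q.\end{cases}
\]
The $\beta$ terms count exactly the interior points and the vertices of the lower hull other than its two ends. The other terms count the remaining vertices. Thus the score is the enclosed weight, and Theorem~\ref{thm:weighted} applies.

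\paragraph{Empty polygons.} A convex polygon is empty if no input point lies in its interior. Use the preceding weights with $c\equiv-n$, and add $n+1$ to every edge weight. A polygon with $j$ vertices and $i$ interior points has score $j-ni$, which is negative if $i\ge1$. An empty triangle always exists, so a maximum-score polygon is a largest empty one. It is found in $\Ot(n^\tau)$ time.

\paragraph{Use of generative AI.} This manuscript, including its proofs, was produced by an AI system.

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{1pt}
\bibitem{ck} V\'aclav Chv\'atal and Gheza Klincsek. Finding largest convex subsets. \emph{Congressus Numerantium}, 29:453--460, 1980.
\bibitem{eg} Herbert Edelsbrunner and Leonidas J. Guibas. Topologically sweeping an arrangement. \emph{Journal of Computer and System Sciences}, 38(1):165--194, 1989.
\bibitem{eppstein} David Eppstein. \emph{Forbidden Configurations in Discrete Geometry}. Cambridge University Press, 2018.
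\bibitem{dd} Filippo di Gravina and Francesco Damiano Di Gregorio. Deterministic algorithms for range LIS and its relatives. Preprint, arXiv:2611.40031, 2026.
\bibitem{zwick} Uri Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. \emph{Journal of the ACM}, 49(3):289--317, 2002.
\bibitem{dey} Tamal K. Dey. Improved bounds for planar $k$-sets and related problems. \emph{Discrete \& Computational Geometry}, 19(3):373--382, 1998.
\bibitem{lrt} Richard J. Lipton, Donald J. Rose, and Robert E. Tarjan. Generalized nested dissection. \emph{SIAM Journal on Numerical Analysis}, 16(2):346--358, 1979.
\bibitem{openai} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \url{https://github.com/openai/math}, 2026.
\bibitem{advxxz} Josh Alman, Ran Duan, Virginia Vassilevska Williams, Yinzhan Xu, Zixuan Xu, and Renfei Zhou. More asymmetry yields faster matrix multiplication. In \emph{Proceedings of the ACM-SIAM Symposium on Discrete Algorithms (SODA)}, 2025.
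\bibitem{av} Josh Alman and Virginia Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. Preprint, arXiv:2610.06783, 2026.
\bibitem{cimy} Timothy M. Chan, Reina Itakura, Zhiyuan Ma, and Yuancheng Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. Preprint, arXiv:2610.42012, 2026.
\bibitem{mrsw} Joseph S. B. Mitchell, G\"unter Rote, Gopalakrishnan Sundaram, and Gerhard Woeginger. Counting convex polygons in planar point sets. \emph{Information Processing Letters}, 56(1):45--49, 1995.
\bibitem{ar} David Avis and David Rappaport. Computing the largest empty convex subset of a set of points. In \emph{Proceedings of the First Annual Symposium on Computational Geometry}, pp. 161--167, 1985.
\bibitem{deo} David P. Dobkin, Herbert Edelsbrunner, and Mark H. Overmars. Searching for empty convex polygons. \emph{Algorithmica}, 5:561--571, 1990.
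\bibitem{islands} C. Bautista-Santiago, J. M. D\'iaz-B\'a\~nez, D. Lara, P. P\'erez-Lantero, J. Urrutia, and I. Ventura. Computing optimal islands. \emph{Operations Research Letters}, 39(4):246--251, 2011.
\bibitem{lt} Richard J. Lipton and Robert E. Tarjan. A separator theorem for planar graphs. \emph{SIAM Journal on Applied Mathematics}, 36(2):177--189, 1979.
\bibitem{szekely} L\'aszl\'o A. Sz\'ekely. Crossing numbers and hard Erd\H os problems in discrete geometry. \emph{Combinatorics, Probability and Computing}, 6(3):353--358, 1997.
\bibitem{agm} Noga Alon, Zvi Galil, and Oded Margalit. On the exponent of the all pairs shortest path problem. \emph{Journal of Computer and System Sciences}, 54(2):255--262, 1997.
\bibitem{an} Noga Alon and Moni Naor. Derandomization, witnesses for Boolean matrix multiplication and construction of perfect hash functions. \emph{Algorithmica}, 16:434--449, 1996.
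\bibitem{eorw} David Eppstein, Mark Overmars, G\"unter Rote, and Gerhard Woeginger. Finding minimum area $k$-gons. \emph{Discrete \& Computational Geometry}, 7:45--58, 1992.
\end{thebibliography}}
\end{document}
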